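\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[capitalise,nameinlink,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pls}{\textup{\textsf{PLS}}}
\newcommand{\pspace}{\textup{\textsf{PSPACE}}}
\newcommand{\bpp}{\textup{\textsf{BPP}}}
\newcommand{\maxsat}{\textup{\textsc{MaxSat/1-Flip}}}
\newcommand{\pick}{\textup{\textsc{Pick}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the Smoothed Hardness of Better-Response Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the \pspace-hardness of local search survives smoothed analysis. For every language in \pspace{} we give a polynomial-time reduction to congestion games with two strategies per player and one break-point per resource. The reduction fixes only the combinatorial structure of the game; all costs are then drawn independently and uniformly from $[0,1]$. With probability exponentially close to one, and from all but an exponentially small fraction of the strategy profiles, \emph{every} better-response sequence takes $2^{N^{\Omega(1)}}$ steps, where $N$ is the size of the game, and ends in an equilibrium that encodes the answer. Thus no pivoting rule converges in smoothed polynomial time, even with random restarts. Moreover, no algorithm finds a reachable equilibrium in smoothed polynomial time, unless $\pspace=\bpp$.

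A long run needs exponentially small cost differences, and a reduction that does not see the noise cannot plant them. In our games the dynamics manufacture them. They measure the random costs, solve subset-sum problems on the measurements, and assemble a more precise, and therefore longer-running, computer that repeats the process.

Finally, we derive the same conclusions for weighted Max-SAT under the best-, first- and random-improvement rules.
\end{abstract}

\section{Introduction}

Better-response dynamics are the simplest account of how selfish agents might reach an equilibrium: as long as somebody can lower her cost by changing strategy, she does so. In congestion games this process always terminates, because it is local search on a potential function~\cite{Ros73}. Its worst-case theory is that of the class \pls{}~\cite{JPY88}. Using tight reductions~\cite{SY91}, Fabrikant, Papadimitriou and Talwar~\cite{FPT04} reached three negative conclusions. Finding a pure Nash equilibrium is \pls-complete. There are profiles from which every better-response sequence is exponentially long. And it is \pspace-hard to find an equilibrium that is \emph{reachable} from a given profile.

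The instances behind these results use numbers of exponentially different sizes, so one may hope that they are artefacts. Smoothed analysis~\cite{ST04} tests this hope by perturbing the numbers at random. It has given polynomial or quasipolynomial bounds for Max-Cut under single flips~\cite{ET11,ER17,ABPW17,CGV20} and for network coordination games~\cite{BKM20}. Giannakopoulos, Grosz and Melissourgos~\cite{GGM} developed a common framework for local search with linear objectives and introduced smoothed models of congestion games. They proved that all better-response dynamics converge in smoothed polynomial time when a deviation changes only constantly many resources. They left general games open, and asked whether the hardness of a local search problem can persist once its input is perturbed.

There are good reasons to doubt that it can. Smoothed hardness is usually derived from hardness of approximation, as for bimatrix games~\cite{BBHR20}, but approximate local optima are easy to find in the present setting~\cite{OPS04,Gia24}. Since the potential has polynomial range, almost all steps of an exponentially long sequence must have exponentially small gain, and any move fixed in advance is exponentially unlikely to have such a gain. Random numbers do have subsets with exponentially close sums~\cite{Lue98}. However, a reduction does not see the noise, and even if it did, finding such subsets appears to be intractable. The best known polynomial-time method reaches only a difference of $n^{-\Theta(\log n)}$ on $n$ numbers~\cite{KK82}, and this is nearly optimal under lattice assumptions~\cite{VV25}.

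The closest lower bound is due to Michel and Scott~\cite{MS24}. They construct graphs with random weights on which, from a random cut, \emph{some} execution of the 3-FLIP algorithm takes $2^{\Omega(\sqrt n)}$ steps. Their executions choose subsets of the weights with exponentially precise sums, an idea that we borrow. The subsets are chosen by the pivoting rule, so the bound leaves open whether natural rules are fast, and it gives no computational hardness. Christ and Yannakakis~\cite{CY23} prove strong smoothed lower bounds for policy iteration. There, exponentially small quantities are available as products of transition probabilities, which a linear objective does not offer.

\subsection{Our Results and Outline}

Our main result, \cref{thm:main}, is that the second and third conclusions above both survive smoothing. It holds in the step-function model of~\cite{GGM}, recalled in \cref{sec:model}, at the largest noise level that the model permits. It holds for every pivoting rule, including rules that know all costs and have unlimited computing power. The starting profile is chosen \emph{independently} of the noise, and may be uniformly random. We know of no earlier \pspace-hardness result for local search that withstands additive noise, and of no earlier smoothed lower bound for a linear objective that holds for all pivoting rules from such a start.

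The proof makes the dynamics solve the subset-sum problems that the reduction cannot solve. In \cref{sec:programs} we show how better responses execute programs. A program of polynomial length needs only polynomial weights and tolerates noise, while a computation of length $T$ needs weights of precision $T^{-O(1)}$. In \cref{sec:calibration} we show the converse: in time $T$, a program can assemble weights of precision about $T^{-D}$ from polynomially many random costs, for any constant $D$ of our choice. Thus precision buys time, and time buys more precision. After polynomially many rounds the game contains a computer that can run for exponential time. \Cref{sec:proof} completes the proof and discusses its limitations. In \cref{sec:maxsat} we transfer the result to Max-SAT.

Simulating computations by local search goes back to~\cite{JPY88,Kre89,SY91}, and Orponen~\cite{Orp96} drives such a simulation with a clock. Our subset-sum routine cancels one block of digits at a time, as in~\cite{BKW03,Wag02,FP05}, and is analysed by pairwise independence, as in~\cite{IN96}. The new ingredient is the loop in which the dynamics measure their own costs and rebuild themselves at a finer precision.

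\section{Smoothed Congestion Games}
\label{sec:model}

We write $[n]=\{1,\dots,n\}$. Logarithms are to base $2$.

\paragraph{Congestion games}
Each player chooses a strategy, which is a set of resources, from a given list. The load $\ell_r$ of a resource $r$ is the number of players using it. We only need step-function latencies with a single \emph{break-point} $\beta_r$ and a \emph{jump} $\alpha_r\ge0$: each user of $r$ pays $\alpha_r$ if $\ell_r\ge\beta_r$, and nothing otherwise. A \emph{better response} is a change of strategy that strictly lowers the total payment of the deviating player. The amount she saves equals the decrease of Rosenthal's potential
\begin{equation}\label{eq:potential}
\Phi=\sum_r\alpha_r\max(0,\ell_r-\beta_r+1).
\end{equation}
Hence every maximal sequence of better responses is finite and ends in a pure Nash equilibrium. We call that equilibrium \emph{reachable} from the first profile of the sequence.

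\paragraph{Smoothed model}
The \emph{skeleton} of a game consists of everything except the jumps, and $N$ denotes its size. In the model of~\cite{GGM} an adversary chooses the skeleton, and the jumps are drawn independently from densities $f_r:[0,1]\to[0,\phi]$. We always use the uniform distribution on $[0,1]$, which is admissible for every $\phi\geq1$. Algorithms access the jumps by querying their binary digits.

\paragraph{Boolean form}
Our players have two strategies each, so we treat them as Boolean variables. A resource is then specified by a set of literals and a break-point, and its load is the number of true literals.\footnote{A strategy may come out empty. To avoid this, add to it a private resource with break-point $2$, which never costs anything.} The \emph{gain} of a flip, with respect to a cost function, is the decrease that it causes. The \emph{sensitivity} of a function is the largest absolute gain of any flip.

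A \emph{term} is a conjunction of literals with a positive weight, which is paid when the conjunction is true. A \emph{term system} is a sum of terms. By~\eqref{eq:potential}, a resource whose break-point equals its number of literals is a term of weight $\alpha_r$. To \emph{realise} a term of integer weight $\omega$ we use $3\omega$ copies of this resource. By Hoeffding's inequality,
\begin{equation}\label{eq:realise}
\text{the realised weight lies in $[\omega,2\omega]$, except with probability $2e^{-\omega/6}$.}
\end{equation}
This is efficient only when $\omega$ is polynomially bounded.

\section{Smoothed Hardness of Better-Response Dynamics}
\label{sec:main}

\begin{theorem}\label{thm:main}
For every language $L\in\pspace$ there is a polynomial-time algorithm that maps a string $\mathbf x$ of length $n$ to a skeleton, with two strategies per player and one break-point per resource, and to a distinguished player. There is a set $\Sigma^*$ of profiles, depending only on the skeleton and containing all but a $2^{-\Omega(n)}$ fraction of all profiles, with the following property. With probability $1-2^{-\Omega(n)}$ over independent uniform jumps, every maximal better-response sequence that starts in $\Sigma^*$
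\begin{enumerate}[(a)]
\item has at least $2^n$ steps, and
\item ends in an equilibrium in which the distinguished player uses her first strategy if and only if $\mathbf x\in L$.
\end{enumerate}
The algorithm also outputs an element of $\Sigma^*$.
\end{theorem}

Fixing any $L$ gives an unconditional lower bound.

\begin{corollary}\label{cor:long}
There are a constant $\zeta>0$ and skeletons of arbitrarily large size $N$ for which the following holds with probability $1-2^{-\Omega(N^\zeta)}$, over uniform jumps and $\lfloor2^{N^\zeta}\rfloor$ independent uniformly random profiles. From none of these profiles does a better-response sequence reach an equilibrium within $2^{N^\zeta}$ steps.
\end{corollary}

\begin{corollary}\label{cor:bpp}
Suppose that a randomised polynomial-time algorithm, given a skeleton, uniform jumps and a starting profile, outputs a reachable equilibrium with probability at least $2/3$. Then $\pspace=\bpp$. This holds even if the algorithm only has to succeed on a uniformly random starting profile.
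\end{corollary}

\begin{proof}
Run the algorithm on the skeleton of \cref{thm:main}, answering its queries about the jumps with random bits, and report the strategy of the distinguished player. This decides $L$ with probability at least $2/3-2^{-\Omega(n)}$.
\end{proof}

The next three sections prove \cref{thm:main}. Throughout, $k$ is a sufficiently large integer, which will be polynomial in $n$.

\section{Programs in a Potential Function}
\label{sec:programs}

A \emph{device} is a cost function $F:\{0,1\}^X\to\mathbb R$. We first say what it means to use a device as a subroutine. The definition has a tolerance $\theta\in\{0,\frac12\}$. The value $\theta=0$ describes ordinary better responses, and $\theta=\frac12$ leaves room for errors in the weights.

\begin{definition}[Calls]\label{def:call}
A flip is \emph{allowed} if its gain exceeds $-\theta$, and \emph{strong} if its gain exceeds $\theta$. A \emph{call} to $F$ consists of a start assignment $\mathbf a$, a set $Y\subseteq X$ of \emph{released} variables, a clause $\chi$ over $Y$, and a list of \emph{outputs} in $Y$. The call is \emph{$\theta$-proper}, with \emph{result} $\mathbf b$ and \emph{duration} $T$, if every finite sequence of allowed flips in $Y$ that starts from $\mathbf a$ satisfies the following.
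\begin{enumerate}[(a)]
\item If $\chi$ is false at the end of the sequence, then some flip in $Y$ is strong there.
\item If $\chi$ is true at some point of the sequence, then at its end $\chi$ is true and the outputs equal $\mathbf b$, and the sequence has at least $T$ flips.
\end{enumerate}
\end{definition}

A \emph{program} over $F$ is a straight-line computation on bits. It begins with its input bits. It continues with \emph{gates}, which are Boolean functions of at most two earlier bits, and with calls to $F$, whose results supply new bits. In a call, $Y$, $\chi$ and the outputs are fixed in advance, while each coordinate of $\mathbf a$ is a specified earlier bit. The program ends with gates that produce its output.

\subsection{Controllers}

We turn a program into a term system, its \emph{controller}. The program is laid out as a sequence of \emph{steps}. Step $t$ has two new variables $y_{t,0},y_{t,1}$, its \emph{flags}, and raising $y_{t,b}$ (setting it to $1$) records that the step produced the bit $b$. Let $e_t=\bar y_{t,0}\wedge\bar y_{t,1}$ express that step $t$ is \emph{empty}; beyond the last step, $e_t$ is the constant true.

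Each flag has a set of \emph{guards}, which are conjunctions that must be false for it to be raised. Each step has a set of \emph{holds}, which are conjunctions that push device variables towards prescribed values. They are defined as follows, and there are no others.
\begin{itemize}
\item An input bit takes one step, without guards or holds.
\item A gate $\psi$ applied to the bits of steps $t_1,t_2$ takes one step $t$. For all $b_1,b_2$, the conjunction $y_{t_1,b_1}\wedge y_{t_2,b_2}$ is a guard of $y_{t,1-\psi(b_1,b_2)}$. Gates with fewer arguments are analogous.
\item A call takes four steps, named \emph{set}, \emph{check}, \emph{release} and \emph{done}, followed by one \emph{read} step per output. In the first four, flag $1$ has the constant true as a guard, so only flag $0$ can be raised.

If the start value of $x\in X$ is the bit of step $t'$, the \emph{mismatches} of $x$ are $y_{t',1}\wedge\bar x$ and $y_{t',0}\wedge x$. A step \emph{holds} $x$ if these are among its holds. The set and check steps hold all of $X$, and the remaining steps of the call hold $X\setminus Y$.

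All mismatches are guards of flag $0$ of the check step. The conjunction $\neg\chi$ is a guard of flag $0$ of the done step. In the read step of an output $o$, the literal ``$o\ne b$'' is the guard of flag $b$.
\end{itemize}

Let $\Delta\ge1$ be an integer bound on the sensitivity of $F$, and put $W=4\Delta$, $R=8W(|X|+1)$ and $H=4R$. The controller has the following terms, for all $t$ and $b$:
\begin{center}
\begin{tabular}{lll}
progress terms & $e_t$ & of weight $R$,\\
order terms & $y_{t,0}\wedge y_{t,1}$, and $y_{t,b}\wedge e_{t-1}$ if $t>1$ & of weight $H$,\\
guard terms & $y_{t,b}\wedge e_{t+1}\wedge\Gamma$, for each guard $\Gamma$ of $y_{t,b}$ & of weight $H$,\\
hold terms & $y_{t,b}\wedge e_{t+1}\wedge\Gamma$, for each hold $\Gamma$ of step $t$ & of weight $W$.
\end{tabular}
\end{center}
Let $G$ be the sum of $F$ and the controller. In the next two lemmas, each term of the controller may have any weight between the listed value and twice that value.

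An assignment is \emph{regular at time $t$} if each of the steps $1,\dots,t$ has exactly one raised flag, all later steps are empty, and no guard of the raised flag of step $t$ is true. We then call step $t$ and its raised flag \emph{current}. The following lemma is a direct calculation, deferred to \cref{sec:omitted}.

\begin{lemma}\label{lem:moves}
In an assignment that is regular at time $t$, the gains with respect to $G$ are as follows.
\begin{enumerate}[(a)]
\item Raising $y_{t+1,b}$ has gain above $1$ if none of its guards is true. Every other flip of a flag has gain below $-1$.
\item A flip of $x\in X$ that makes a guard of the current flag true has gain below $-1$.
\item Consider any other flip of $x\in X$. If the current step holds $x$, the gain is above $1$ when the flip brings $x$ to its start value, and below $-1$ otherwise. If it does not hold $x$, the gain is the same as in $F$.
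\end{enumerate}
In particular, allowed flips preserve regularity.
\end{lemma}

\begin{lemma}\label{lem:compose}
Suppose that all calls made by the program on input $\mathbf x$ are $\theta$-proper. Consider the following call to $G$. It starts from a regular assignment in which exactly the input steps are nonempty and record $\mathbf x$; the device variables are arbitrary. All variables are released, the clause says that the last step is nonempty, and the outputs are the flags $y_{t,1}$ of the output steps. This call is $\theta$-proper. Its result is the output of the program, and its duration is one more than the sum of the durations of the program's calls.
\end{lemma}

\begin{proof}
Consider a sequence of allowed flips. By \cref{lem:moves}, all its assignments are regular and no flag is ever lowered. We show by induction on time that the steps record the correct bits, and that a strong flip exists while the last step is empty. If the next step is a gate, a set step or a release step, then exactly one of its flags has no true guard. That flag is the correct one, and raising it is strong.

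Suppose that a set step is current. If some device variable differs from its start value, then flipping it is strong and the check step cannot be raised. Otherwise, raising the check step is strong. So the device is at $\mathbf a$ when the check step is raised, and it stays there until the release step is raised.

From then until the end of the call, the variables outside $Y$ do not move, and every allowed flip in $Y$ has the same gain as in $F$. These flips therefore form a sequence as in \cref{def:call}. While the release step is current and $\chi$ is false, the done step cannot be raised. In that case \cref{def:call}(a) supplies a strong flip, because the release step neither guards nor holds any variable of $Y$. Once $\chi$ is true, raising the done step is strong. By \cref{def:call}(b), the number of flips made in $Y$ is by then at least the duration of the call, and from then on the outputs equal its result. Hence in each read step exactly the correct flag can be raised, and raising it is strong.
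\end{proof}

\subsection{Long Computations}

Nesting controllers gives long computations. What matters for us is that the weights are polynomial in the running time, and not exponential in the size of the circuit.

\begin{lemma}\label{lem:iterator}
There is an absolute integer constant $C$ with the following property. Let $f$ be a circuit with equally many inputs and outputs and total size at most $B$, where $B\geq2$, and let $2\le T\le2^B$. In time $B^{O(1)}$ one can construct a term system $M$ with at most $B^C$ terms and integer weights at most $(BT)^C$, and an integer $T'\ge T$, such that for every $\mathbf x$ there is a $\frac12$-proper call to $M$ with result $f^{T'}(\mathbf x)$ and duration $T'$. Only the start assignment of the call depends on $\mathbf x$, and it is computable in time $B^{O(1)}$.
\end{lemma}

\begin{proof}
Let $M^{(0)}$ be the controller of the program that evaluates $f$, over the empty device. Obtain $M^{(l)}$ from $M^{(l-1)}$ by adding the controller of the program that calls $M^{(l-1)}$ a total of $B$ times, using each result as the next input. By \cref{lem:compose} and induction, $M^{(l)}$ has $\frac12$-proper calls that compute the $B^l$-th iterate of $f$ with duration $B^l$. Take $M=M^{(j)}$ and $T'=B^j$, where $j\le B$ is least with $B^j\ge T$.

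Each controller has $O(B^2)$ steps, so there are $O(B^3)$ variables in all, and each controller has $O(B^5)$ terms. Its weights are $O(B^3)$ times the bound on the sensitivity of its device. This bound therefore grows by a factor $O(B^8)$ per level. Since $B^{j+1}\le B^2T$, the claim follows.
\end{proof}

We call $M$ an \emph{iterator} for $f$. Its weights are too large to be realised as in~\eqref{eq:realise}. The next section builds them out of noise.

\section{Calibrating the Noise}
\label{sec:calibration}

With $C$ as in \cref{lem:iterator}, fix
\[
D=C+1,\qquad B=k^4,\qquad s=(2k)^D,\qquad g=(4k)^D,
\]
and let $\gamma$ be the power of two with $s\le1/\gamma<2s$. The calibration proceeds in stages $i=0,\dots,k$, with precision parameters
\[
E_i=\gamma\,2^{-Di},\qquad \eps_i=\frac{E_i}{gk},\qquad \delta_i=\frac{\eps_i}{k^2}.
\]

\subsection{The Device}

The device contains two \emph{probe} variables $p,p'$ and the variables of several iterators, specified in \cref{sec:stages}. The terms of these iterators are \emph{not} part of the game. The only resources of the device are \emph{tuning resources}. Each of these has two private \emph{switch} variables, a \emph{side} (left or right), and a \emph{cell}, which is a possibly empty conjunction of literals of one iterator.

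The literals of a tuning resource $r$ are its two switches, the $m$ literals of its cell, and either $p,\bar p'$ (if $r$ is left) or $\bar p,p'$ (if $r$ is right). Its break-point is $m+3$. Let $u_r$ be the number of false literals among its switches and its cell. Let $d_r=p-p'$ if $r$ is left, and $d_r=p'-p$ if $r$ is right. By~\eqref{eq:potential}, the cost of the device is
\begin{equation}\label{eq:device}
F=\sum_r\alpha_r\max(0,\,1+d_r-u_r).
\end{equation}
Its sensitivity is at most the number of tuning resources. To \emph{switch on} a set $S$ means to set the switches of the resources in $S$ to $1$ and all other switches to $0$. Resources outside $S$ then contribute nothing to~\eqref{eq:device}.

\begin{lemma}[Comparisons]\label{lem:compare}
Almost surely the following holds. For every nonempty set $S$ of tuning resources whose cells can be satisfied simultaneously, there is a $0$-proper call that returns the sign of
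\[
\Lambda=\sum_{r\in S\text{ left}}\alpha_r-\sum_{r\in S\text{ right}}\alpha_r .
\]
Only its start assignment depends on $S$.
\end{lemma}

\begin{proof}
Switch on $S$, satisfy its cells and set $p=p'=0$. Release $p$ and $p'$, and take them as outputs, with $\chi=p\vee p'$. As a function of the probes, $F$ equals a constant plus $(p-p')\Lambda$, and almost surely $\Lambda\ne0$. So exactly one probe has positive gain, namely $p$ if $\Lambda<0$ and $p'$ if $\Lambda>0$. After it flips, both probes have negative gain.
\end{proof}

\paragraph{The unit}
Comparisons only reveal ratios, so we need a unit. Take $8gk$ left and $8gk$ right resources with empty cells, and compare each left one with each right one. Let $r_*$ be a left resource that beats the largest number of right ones. Except with probability $2e^{-k}$, some left jump lies in $[1-\frac1{8g},1]$ and some right jump lies in $[1-\frac1{4g},1-\frac1{8g})$. Then $r_*$ beats this right resource too, so
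\begin{equation}\label{eq:unit}
\alpha_{r_*}\ge1-\tfrac1{4g}.
\end{equation}
From now on the \emph{weight} of $r$ is $w_r=\alpha_r/\alpha_{r_*}$, and $w(S)=\sum_{r\in S}w_r$. The \emph{value} $v(S)$ is the weight of the left resources in $S$ minus the weight of the right ones. A comparison returns the sign of $v(S)$.

\paragraph{Installing an iterator}
Let $M$ be an iterator with at most $B^C$ terms and largest weight $A$. The \emph{cells of a term} $\lambda_1\wedge\dots\wedge\lambda_m$ of weight $\omega$ are
\[
\bar\lambda_1,\qquad \lambda_1\wedge\bar\lambda_2,\qquad\dots,\qquad \lambda_1\wedge\dots\wedge\lambda_{m-1}\wedge\bar\lambda_m,\qquad \lambda_1\wedge\dots\wedge\lambda_m .
\]
The last cell has \emph{target} $s/2+\omega/A$, and the others have target $s/2$. We say that $M$ is \emph{installed} once the program has found, for each term and each of its cells, a set of left resources with that cell whose weight is within $1/(4AB^C)$ of the target. These sets must be pairwise disjoint.

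\begin{lemma}\label{lem:install}
If $M$ is installed, then every $\frac12$-proper call to $M$ can be made as a $0$-proper call to $F$, with the same result and duration.
\end{lemma}

\begin{proof}
Switch on the union of the sets and fix $p=p'=0$. Every assignment satisfies exactly one cell of each term. So, as a function of the variables of $M$,
\[
F=\text{constant}+\frac{\alpha_{r_*}}{A}\,(M+\eta),\qquad\text{where }|\eta|\le\tfrac14\text{ everywhere}.
\]
A flip with positive gain in $F$ thus has gain above $-\frac12$ in $M$. A flip with gain above $\frac12$ in $M$ has positive gain in $F$.
\end{proof}

\subsection{Rulers}

In this subsection fix $i\ge1$ and write $\delta=\delta_i$. Let $h=h_i$ be the integer with $1000\delta\le2^{-h}<2000\delta$, so that $h=O(k)$.

\begin{definition}[Rulers and clouds]
An \emph{$i$-ruler} consists of disjoint sets $U_1,\dots,U_h,Z$ of resources with empty cells, such that
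\[
2^{-j}-8\delta<v(U_j)<2^{-j}\quad\text{for all }j\in[h],\qquad\text{and}\qquad -1<v(Z)<-1+8\delta .
\]
An \emph{$i$-cloud} is a family of disjoint nonempty sets of resources with empty cells, none containing $r_*$, with the following property. For every $\tau\in\{\pm2^{-j}:0\le j\le h\}$, every open interval of length $\delta$ inside $[\tau-10\delta,\tau+10\delta]$ contains the value of a member.
\end{definition}

A cloud may have many members with useless values, and we are not told which ones they are.

\begin{lemma}\label{lem:measure}
Given an $i$-ruler and a tuning resource $r$ outside it, $h$ comparisons yield an estimate $\hat w_r$ with $|\hat w_r-\min(w_r,1)|\le\eps_i$.
\end{lemma}

\begin{proof}
For a multiple $\vartheta$ of $2^{-h}$ in $[0,1)$, let $U(\vartheta)$ be the union of the sets $U_j$ given by the binary expansion of $\vartheta$. If $r$ is right, the sign of $v(U(\vartheta)\cup\{r\})$ compares $\vartheta$ with $w_r$. If $r$ is left, the sign of $v(U(\vartheta)\cup Z\cup\{r\})$ compares $\vartheta$ with $1-w_r$. Both tests are correct up to an additive error of $8(h+1)\delta$. Binary search on $\vartheta$ therefore has error at most $2^{-h}+8(h+1)\delta\le k^2\delta=\eps_i$.
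\end{proof}

\begin{lemma}\label{lem:ruler}
Given an $i$-cloud, let $U_0=\{r_*\}$. An $i$-ruler can be computed in polynomial time from the signs of the values of all unions of at most three sets, each being a member of the cloud or $U_0$.
\end{lemma}

\begin{proof}
Let each of $S,S'$ be $U_0$, a member of positive value, or a union of two such members. Write $S\prec S'$ if some member $Q$ of negative value satisfies $v(S)+v(Q)<0<v(S')+v(Q)$. We call $Q$ a \emph{witness}. This relation can be read off from the given signs, and it implies $v(S)<v(S')$.

Suppose that $j<h$ and that we have $U_j$ with $2^{-j}-8\delta<v(U_j)\le2^{-j}$, as is the case for $j=0$. Put $\mu=v(U_j)/2$. Call a member $S$ of positive value \emph{low} if there is a member $S'$ with $S\prec S'$ and $S\cup S'\prec U_j$. Every low member has value below $\mu$. Let $U_{j+1}$ be a low member that is maximal with respect to $\prec$.

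The cloud has members $S_1,S_2$ with values in $(\mu-3\delta,\mu-2\delta)$ and $(\mu-\delta,\mu)$, respectively. It also has members whose negated values lie in $(\mu-2\delta,\mu-\delta)$ and in $(2\mu-2\delta,2\mu-\delta)$. These witness $S_1\prec S_2$ and $S_1\cup S_2\prec U_j$. Hence $S_1$ is low, and $U_{j+1}$ exists. If $v(U_{j+1})\le\mu-4\delta$, then a member with negated value in $(\mu-4\delta,\mu-3\delta)$ witnesses $U_{j+1}\prec S_1$, contradicting maximality. So
\[
2^{-j-1}-8\delta<\mu-4\delta<v(U_{j+1})<\mu\le2^{-j-1},
\]
which continues the induction.

Finally, let $S'$ certify that $U_1$ is low, and let $Z$ witness $U_1\cup S'\prec U_0$. Since $v(S')>v(U_1)>\frac12-4\delta$, we get $1-8\delta<-v(Z)<1$. The chosen members have distinct values, so they are disjoint.
\end{proof}

\subsection{Hitting a Target}

A \emph{group} is a set of $g$ tuning resources with the same side and the same cell. In stage $i$, given a group and a target $\tau$ with $|\tau-s/2|\le1$, we \emph{select} $s$ of its resources as follows.

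Write $E=E_i$. Measure the resources with an $i$-ruler and set $\hat V_r=\lfloor\hat w_r/E\rfloor\bmod2^{Di}$. For $i=0$ all $\hat V_r$ are zero, so no ruler is needed. Then run $\pick(D,\tau')$ on the group, where $\tau'=\lfloor\tau/E-s/2\rfloor$.

The procedure $\pick(l,c)$ acts on a block of $(4k)^l$ resources and returns $(2k)^l$ of them. For $l=0$ it returns the single resource. For $l\ge1$ it does the following.
\begin{enumerate}
\item Split the block into $2k$ pairs of sub-blocks of equal size. Run $\pick(l-1,c)$ on both sub-blocks of the first pair, and $\pick(l-1,0)$ on all others.
\item Keep one of the two returned sets from each pair, and return their union. Let $i'=i+\lceil\log 2g\rceil\le2k$. Beyond the first $i'$ pairs, keep the first set. In the first $i'$ pairs, make the lexicographically first choice for which the $\hat V_r$ in the union sum to $c$ modulo $2^{li}$. If there is no such choice, the procedure \emph{fails} and keeps the first set of every pair.
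\end{enumerate}
We call the second item a \emph{search}. It has $2^{i'}\le2^{i+2}g$ candidates. A selection makes fewer than $g$ searches, and everything else takes polynomial time. So it controls $Di$ bits in time $2^ik^{O(1)}$.

For the analysis we need the following standard estimate, proved in \cref{sec:omitted}.

\begin{lemma}\label{lem:density}
Let $s$ be sufficiently large. Consider the sum of $s$ independent variables, all uniform on a real interval of length $K$, or all uniform on $K\ge2$ consecutive integers. At every point (respectively, integer) within $10K$ of its mean, its density (respectively, probability mass) is at least $1/(2sK)$.
\end{lemma}

\begin{lemma}\label{lem:select}
Fix a unit satisfying~\eqref{eq:unit} and, if $i\ge1$, an $i$-ruler. Let $S$ be selected for the target $\tau$ from a group with fresh uniform jumps. For every interval $I\subseteq[\tau-E_i,\tau+E_i]$, with probability at least
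\[
\frac{|I|}{32s^3E_i}
\]
we have $w(S)\in I$, and all weights in the group are at most $1-3\eps_i$.
\end{lemma}

\begin{proof}
Write $E=E_i$ and $\eps=\eps_i$. With probability $\alpha_{r_*}^g\ge3/4$ all weights in the group are below $1$, and conditionally they are uniform on $[0,1)$. Decompose them as
\[
w_r=\gamma P_r+EV_r+\rho_r,\qquad 0\le P_r<1/\gamma,\quad 0\le V_r<2^{Di},\quad 0\le\rho_r<E,
\]
with $P_r,V_r$ integers. Condition further on $3\eps\le\rho_r\le E-3\eps$ for all $r$. The two conditions together have probability at least $\frac34(1-6/k)\ge\frac12$. Under them, all $P_r$, $V_r$ and $\rho_r$ are independent and uniform on their ranges, and $w_r\le1-3\eps$. Moreover, $\hat V_r=V_r$ by \cref{lem:measure}.

Next we bound the probability that a search fails. The outcome of $\pick(l-1,\cdot)$ depends only on the $V_r$ modulo $2^{(l-1)i}$. Condition on these residues, and consider an invocation of $\pick(l,c)$ none of whose sub-calls failed. Every candidate has a sum congruent to $c$ modulo $2^{(l-1)i}$. The next $i$ bits of the sums of the $4k$ returned sets are independent and uniform. Each of two distinct candidates uses a set that the other does not, so the next $i$ bits of the candidates' sums are uniform and pairwise independent. The expected number of solutions is $2^{i'-i}\ge2g$. By Chebyshev's inequality there is none with probability at most $1/(2g)$. Hence with probability at least $\frac12$ no search fails.

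Fix values of the $V_r$ for which no search fails. This determines $S$, and
\[
P^*=2^{-Di}\Bigl(\tau'-\sum_{r\in S}V_r\Bigr)
\]
is an integer in $[\tau/\gamma-\frac32s-1,\ \tau/\gamma]$. The mean of $\sum_{r\in S}P_r$ is $s/(2\gamma)-s/2$, which is within $1/\gamma+s+1\le3/\gamma$ of $P^*$. By \cref{lem:density}, this sum equals $P^*$ with probability at least $\gamma/(2s)\ge1/(4s^2)$. In that case
\[
w(S)=E\tau'+\sum_{r\in S}\rho_r .
\]
The last sum has mean $sE/2$, and every point of $I-E\tau'$ is within $2E$ of this mean. By \cref{lem:density} again, $w(S)\in I$ with probability at least $|I|/(2sE)$. Multiplying the four probabilities gives the claim.
\end{proof}

\subsection{The Calibration Program}
\label{sec:stages}

Let $f$ be a circuit of size at most $k$ with equally many inputs and outputs. Our goal is to install an iterator $M_k$ for $f$, given by \cref{lem:iterator} with $T=2^k$. Put
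\[
i_0=\bigl\lceil\log\bigl(12\,(8B^2g)^C\bigr)\bigr\rceil=O(\log k).
\]
For $i_0\le i<k$, let $M_i$ be an iterator, with $T=2^{i+3}g$, for the following circuit. Its input is an instance of a search of stage $i+1$, together with a candidate. It leaves a solution unchanged and replaces any other candidate by the next one, cyclically. The instance consists of $O(k)$ numbers of $O(k)$ bits, so the circuit has size at most $B$. A single call to $M_i$, started at the first candidate, thus carries out any search of stage $i+1$.

For $i_0\le i\le k$, the largest weight $A_i$ of $M_i$ is at most $(8Bg)^C2^{Ci}$. Since $E_i\le2^{-(C+1)i}$, our choice of $i_0$ gives
\begin{equation}\label{eq:budget}
3E_i\le\frac1{4A_iB^C}.
\end{equation}
This inequality closes the loop: the precision reached in stage $i$ suffices for the computer needed in stage $i+1$.

\begin{lemma}\label{lem:calibrate}
In time $k^{O(1)}$ one can construct a device of the form~\eqref{eq:device} and a program over it such that, with probability $1-2^{-\Omega(k)}$ over the jumps of the device, all calls of the program are $0$-proper and the program installs $M_k$.
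\end{lemma}

\begin{proof}
The program first finds the unit, and then runs the stages $i=0,\dots,k$. Each stage has its own groups, which no earlier call switches on. We maintain the following invariant at the start of stage $i$: if $i\ge1$ then an $i$-ruler is known, and if $i>i_0$ then $M_{i-1}$ is installed.

Under this invariant the program can make selections. For $i\le i_0$ a search has $k^{O(1)}$ candidates and is carried out by gates. For $i>i_0$ it is carried out by a call to $M_{i-1}$, which is $0$-proper by \cref{lem:install}. Given the jumps used in earlier stages, the outcomes in different groups are independent, and \cref{lem:select} applies to each of them. The stage has two tasks.

\emph{The next ruler} (if $i<k$). Write $\delta=\delta_{i+1}$ and
\[
\pi=\Bigl(\frac{\delta}{128s^3E_i}\Bigr)^2 .
\]
Since $\delta/E_i=2^{-D}/(gk^3)$, we have $1/\pi=k^{O(1)}$. For each $\tau\in\{\pm2^{-j}:0\le j\le h_{i+1}\}$ we create $\lceil k/\pi\rceil$ sets. Each is the union of a selection with target $s/2+\tau$ from a left group and a selection with target $s/2$ from a right group, both groups having empty cells.

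Divide $[\tau-10\delta,\tau+10\delta]$ into $40$ intervals of length $\delta/2$, and let $(c,c+\delta/2)$ be one of them. A set has its value in this interval whenever its left part has weight in $s/2+c+(\delta/4,\delta/2)$ and its right part has weight in $s/2+(0,\delta/4)$. By \cref{lem:select} this has probability at least $\pi$. So the interval is missed by all the sets with probability at most $e^{-k}$. If no interval is missed, for any $\tau$, then the sets form an $(i+1)$-cloud, and \cref{lem:ruler} gives an $(i+1)$-ruler.

\emph{The next computer} (if $i\ge i_0$). For each term of $M_i$ and each of its cells, take $16ks^3$ left groups with that cell. From each, select a set $S$ for the target $\tau$ of the cell. Accept $S$ if all its estimates $\hat w_r$ are at most $1-2\eps_i$ and their sum is within $2E_i$ of $\tau$.

By \cref{lem:measure}, an accepted set satisfies $|w(S)-\tau|\le2E_i+s\eps_i\le3E_i$. Conversely, the event of \cref{lem:select} with $I=[\tau-E_i,\tau+E_i]$ implies acceptance, and has probability at least $1/(16s^3)$. So some set is accepted, except with probability $e^{-k}$. If this happens for every cell, then $M_i$ is installed, by~\eqref{eq:budget}.

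This restores the invariant. There are $k^{O(1)}$ bad events in all, each of probability at most $2e^{-k}$. The number of resources is $k^{O(1)}$. The sequence of call types is fixed in advance, and only the start assignments depend on earlier results. The computations between calls take polynomial time, so they can be carried out by $k^{O(1)}$ gates.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

\begin{proof}[Proof of \cref{thm:main}]
Let $f$ be the circuit that computes the next configuration of a polynomial-space machine deciding $L$ on inputs of length $n$, leaving halting configurations unchanged. Choose a sufficiently large $k=n^{O(1)}$ that is at least $n$ and at least the size of $f$. The machine then halts within $2^k$ steps.

The main program has $k$ input bits, which it ignores. It runs the program of \cref{lem:calibrate}, calls $M_k$ on the initial configuration for $\mathbf x$, and outputs $1$ if and only if the result is an accepting configuration. Let $G$ be the sum of the device and the controller of this program, constructed with $\Delta\geq k$. The distinguished player is flag $1$ of the last step, and her first strategy is ``true''.

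To handle almost all starting profiles we add $k$ variables $z_1,\dots,z_k$, called \emph{fuses}. Let $m$ be the number of flags of the controller. Let $\Delta'\geq k$ be an integer of size $k^{O(1)}$ that bounds the sensitivity of $G$ whenever the controller's weights are at most twice their listed values. We add the terms
\begin{center}
\begin{tabular}{ll}
$z_j$, and $z_j\wedge y$ for each flag $y$, for all $j\in[k]$ & of weight $W'=4\Delta'$,\\
$\bar z_1\wedge\dots\wedge\bar z_k\wedge\Gamma$, for each order term $\Gamma$ & of weight $H'=4W'(m+1)$.
\end{tabular}
\end{center}
The weights of these terms, and of the terms of the controller, lie between $k$ and $k^{O(1)}$. We realise them as in~\eqref{eq:realise}. Together with the tuning resources, this defines the skeleton, in polynomial time. With probability $1-2^{-\Omega(k)}$, all realised weights are in the range given by~\eqref{eq:realise} and the conclusion of \cref{lem:calibrate} holds. We assume this from now on.

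Let $\Sigma^*$ be the set of profiles in which some fuse is $1$ and at least one of the $k$ input steps is empty. It misses at most a fraction $2^{-k}+(3/4)^k$ of all profiles, and it contains the profile in which the fuses are $1$ and all other variables are $0$. Consider a maximal better-response sequence that starts in $\Sigma^*$.

While some fuse is $1$, lowering a flag has gain at least $W'-\Delta'>0$, and raising a flag has negative gain. If no flag is raised, then setting a fuse to $0$ has positive gain. So the sequence cannot end before all fuses are $0$. Setting the last fuse to $0$ while an order term is true has gain at most $2W'(m+1)-H'<0$. Therefore, when all fuses first become $0$, no order term is true. Flags have only been lowered so far, so some input step is still empty. As input steps have no guards, the assignment is regular at a time less than $k$.

In a regular assignment with all fuses $0$, no added term is true, so setting a fuse to $1$ has negative gain. For any other flip, the added terms matter only if the flip makes an order term true, and such a flip already has negative gain in $G$. From now on, the better responses are thus exactly the flips with positive gain in $G$. By \cref{lem:moves}, the assignment stays regular and the remaining input steps get filled.

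Now apply \cref{lem:compose} with $\theta=0$. All calls are $0$-proper, by \cref{lem:calibrate,lem:install}. So the sequence cannot end before the last step is raised, and that step records whether $\mathbf x\in L$. The call to $M_k$ alone takes at least $2^k\ge2^n$ flips.
\end{proof}

\subsection{Limitations of our main theorem}
\label{sec:limitations}

\begin{enumerate}
\item \Cref{thm:main} concerns the equilibria that the dynamics can reach. It does not show that finding an \emph{arbitrary} equilibrium is hard, so it is not a \pls-hardness result. The game may well have other equilibria, for instance ones in which the controller records false measurements.
\item We use the step-function model in two ways. First, a resource below its break-point costs exactly nothing. This fails in the explicit and polynomial models of~\cite{GGM}, which our proof does not cover. Secondly, the two probes in \cref{lem:compare} have exactly opposite gains, which is what leaves the pivoting rule no choice. This needs loads that can move both up and down. In a binary problem, where the cost is linear in a $0/1$ vector, two moves from the same configuration never change that vector in opposite ways.
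\item We have not tried to optimise the exponent $\zeta$ in \cref{cor:long}, and it is very small. Some of our resources are shared by polynomially many players.
\end{enumerate}

\section{Further Applications}
\label{sec:maxsat}

For specific pivoting rules we can dispense with opposite gains. In \maxsat{} we are given a CNF formula with weighted clauses, and flip one variable at a time so as to increase the weight of the satisfied clauses. This problem is \pls-complete~\cite{Kre89}. Its smoothed running time is polynomial when each variable occurs in at most logarithmically many clauses~\cite{GGM}. We consider three standard rules:
\begin{itemize}
\item \emph{best improvement} makes a flip of largest gain;
\item \emph{first improvement} flips the first improving variable in an order that is part of the instance;
\item \emph{random improvement} makes a uniformly random improving flip.
\end{itemize}

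\begin{theorem}\label{thm:maxsat}
For each of these rules, \cref{thm:main} holds for \maxsat{} with independent clause weights uniform on $[0,1]$, and for the sequences generated by that rule. For random improvement, conclusions (a) and (b) hold with probability $1-2^{-\Omega(n)}$ over the choices of the rule, for each start in $\Sigma^*$. Clauses may be repeated and may have polynomial width.
\end{theorem}

\begin{proof}
Paying for a true conjunction is the same as losing the weight of the clause that negates it. So a term system is an instance of \maxsat{}, and only the tuning resources have to be replaced. For a tuning resource $r$, let $\Gamma_r$ be the conjunction of its switches and its cell. In both replacements below, a left resource costs $\alpha_r$ exactly when $\Gamma_r$ is true, provided that the probes are $0$. Hence \cref{lem:install} is unaffected. It remains to check that comparisons return the correct sign under the given rule; the proof of \cref{lem:compose} needs nothing else from them.

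For best improvement, replace $r$ by the term $\Gamma_r\wedge\bar p$ if it is left, and by $\Gamma_r\wedge\bar p'$ if it is right. Add to the device a term $p\wedge p'$ whose weight exceeds the number of tuning resources, realised as in~\eqref{eq:realise}, and increase $\Delta$ accordingly. When the release step of a comparison becomes current, \cref{lem:moves} shows that only $p$ and $p'$ can have positive gain. Their gains are the total left jump and the total right jump of $S$, respectively. The rule flips the probe with the larger gain, which reveals the sign of $v(S)$. Afterwards both probes have negative gain.

For the other two rules use the single probe $p$. Replace $r$ by $\Gamma_r\wedge\bar p$ if it is left, and by $\Gamma_r\wedge p$ if it is right. A comparison releases $p$ from the value $0$. Its done step is replaced by $k$ further copies of the release step, after which $p$ is read. If $v(S)<0$, then $p$ stays at $0$. If $v(S)>0$, then until $p$ flips there are exactly two improving flips, namely $p$ and the next flag, and $p$ does not flip back during the call. First improvement flips $p$ immediately if we put $p$ first in the order. Random improvement flips it before it is read, except with probability at most $2^{-k}$. A union bound over the $k^{O(1)}$ comparisons completes the proof.
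\end{proof}

\section{Conclusion and Open Problems}

We have shown that random costs do not limit what better-response dynamics can compute. The exponential precision that noise removes from a hard instance can be rebuilt by the dynamics themselves, from almost any start and against any pivoting rule. A polynomial smoothed bound for the dynamics must therefore use structural properties of the game, such as the restraint condition of~\cite{GGM}. Choosing the pivoting rule well, or restarting at random, is not enough.

The most interesting remaining case is that of binary problems. Does \cref{thm:maxsat} hold for all pivoting rules? Or does every binary problem have, with high probability, an improving sequence of at most quasipolynomial length from any start that is chosen independently of the noise? In view of \cref{sec:limitations}, the latter would reveal a real difference between binary and integer configurations.

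It would also be interesting to extend \cref{thm:main} to explicit and polynomial latencies and to network congestion games, and to determine the best exponent in \cref{cor:long}.

\appendix

\section{Omitted Proofs}
\label{sec:omitted}

\subsection{Proof of \texorpdfstring{\cref{lem:moves}}{the lemma on regular assignments}}

In a regular assignment, the only true terms of the controller are the progress terms of the empty steps and some hold terms of the current step. At most one hold term per device variable is true, so the true hold terms weigh at most $2W|X|\le R/4$ in total.

For (a), raising $y_{t+1,b}$ removes a progress term and makes no order term true. If none of its guards is true, the only new true terms are hold terms of step $t+1$. The gain is then at least $R-R/4>1$. Raising $y_{t+1,b}$ when one of its guards is true makes a guard term true, and raising any other flag makes an order term true. In both cases the gain is at most $2R+R/4-H<-1$. Lowering a flag makes a progress term true and can remove only hold terms, so its gain is at most $R/4-R<-1$.

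A flip of $x\in X$ affects only $F$ and the guard and hold terms of the current flag. If it makes a guard true, its gain is at most $\Delta+2W-H<-1$, which is (b). Otherwise, if $x$ is held, exactly one hold term changes. It changes by at least $W\geq\Delta+3$, in the direction stated in (c). If $x$ is not held, only $F$ changes. \qed

\subsection{Proof of \texorpdfstring{\cref{lem:density}}{the density estimate}}

The density or mass function of the sum is symmetric about its mean $\mu$. It is also unimodal, being a convolution of log-concave functions. Each summand has standard deviation at least $K/4$ and deviates from its mean by at most $K/2$. By the Berry--Esseen theorem, the sum therefore exceeds $\mu+10K$ with probability $\frac12-O(s^{-1/2})\ge\frac13$, uniformly in $K$. This mass lies in $(\mu+10K,\mu+sK/2]$, an interval of length at most $sK/2$ that contains at most $sK/2$ integers in the discrete case. By symmetry and unimodality, the density or mass within $10K$ of $\mu$ is at least $\frac13\cdot\frac2{sK}\ge\frac1{2sK}$. \qed

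\begin{thebibliography}{BBHR20}
\small

\bibitem[ABPW17]{ABPW17}
O.~Angel, S.~Bubeck, Y.~Peres and F.~Wei. Local max-cut in smoothed polynomial time. \emph{STOC}, 2017.

\bibitem[BBHR20]{BBHR20}
S.~Boodaghians, J.~Brakensiek, S.~B. Hopkins and A.~Rubinstein. Smoothed complexity of 2-player Nash equilibria. \emph{FOCS}, 2020.

\bibitem[BKM20]{BKM20}
S.~Boodaghians, R.~Kulkarni and R.~Mehta. Smoothed efficient algorithms and reductions for network coordination games. \emph{ITCS}, 2020.

\bibitem[BKW03]{BKW03}
A.~Blum, A.~Kalai and H.~Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. \emph{J. ACM} 50(4), 2003.

\bibitem[CGV+20]{CGV20}
X.~Chen, C.~Guo, E.~V. Vlatakis-Gkaragkounis, M.~Yannakakis and X.~Zhang. Smoothed complexity of local Max-Cut and binary Max-CSP. \emph{STOC}, 2020.

\bibitem[CY23]{CY23}
M.~Christ and M.~Yannakakis. The smoothed complexity of policy iteration for Markov decision processes. \emph{STOC}, 2023.

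\bibitem[ER17]{ER17}
M.~Etscheid and H.~R\"oglin. Smoothed analysis of local search for the maximum-cut problem. \emph{ACM Trans. Algorithms} 13(2), 2017.

\bibitem[ET11]{ET11}
R.~Els\"asser and T.~Tscheuschner. Settling the complexity of local max-cut (almost) completely. \emph{ICALP}, 2011.

\bibitem[FP05]{FP05}
A.~D. Flaxman and B.~Przydatek. Solving medium-density subset sum problems in expected polynomial time. \emph{STACS}, 2005.

\bibitem[FPT04]{FPT04}
A.~Fabrikant, C.~Papadimitriou and K.~Talwar. The complexity of pure Nash equilibria. \emph{STOC}, 2004.

\bibitem[GGM22]{GGM}
Y.~Giannakopoulos, A.~Grosz and T.~Melissourgos. On the smoothed complexity of combinatorial local search. arXiv:2211.07547, 2022.

\bibitem[Gia24]{Gia24}
Y.~Giannakopoulos. A smoothed FPTAS for equilibria in congestion games. \emph{EC}, 2024. arXiv:2306.10600.

\bibitem[IN96]{IN96}
R.~Impagliazzo and M.~Naor. Efficient cryptographic schemes provably as secure as subset sum. \emph{J. Cryptology} 9(4), 1996.

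\bibitem[JPY88]{JPY88}
D.~S. Johnson, C.~H. Papadimitriou and M.~Yannakakis. How easy is local search? \emph{J. Comput. Syst. Sci.} 37(1), 1988.

\bibitem[KK82]{KK82}
N.~Karmarkar and R.~M. Karp. The differencing method of set partitioning. Technical report, UC Berkeley, 1982.

\bibitem[Kre89]{Kre89}
M.~W. Krentel. Structure in locally optimal solutions. \emph{FOCS}, 1989.

\bibitem[Lue98]{Lue98}
G.~S. Lueker. Exponentially small bounds on the expected optimum of the partition and subset sum problems. \emph{Random Struct. Algorithms} 12(1), 1998.

\bibitem[MS24]{MS24}
L.~Michel and A.~Scott. Superpolynomial smoothed complexity of 3-FLIP in Local Max-Cut. arXiv:2310.19594, 2024.

\bibitem[OPS04]{OPS04}
J.~B. Orlin, A.~P. Punnen and A.~S. Schulz. Approximate local search in combinatorial optimization. \emph{SIAM J. Comput.} 33(5), 2004.

\bibitem[Orp96]{Orp96}
P.~Orponen. The computational power of discrete Hopfield nets with hidden units. \emph{Neural Computation} 8(2), 1996.

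\bibitem[Ros73]{Ros73}
R.~W. Rosenthal. A class of games possessing pure-strategy Nash equilibria. \emph{Int. J. Game Theory} 2, 1973.

\bibitem[ST04]{ST04}
D.~A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time. \emph{J. ACM} 51(3), 2004.

\bibitem[SY91]{SY91}
A.~A. Sch\"affer and M.~Yannakakis. Simple local search problems that are hard to solve. \emph{SIAM J. Comput.} 20(1), 1991.

\bibitem[VV25]{VV25}
N.~Vafa and V.~Vaikuntanathan. Symmetric perceptrons, number partitioning and lattices. \emph{STOC}, 2025.

\bibitem[Wag02]{Wag02}
D.~Wagner. A generalized birthday problem. \emph{CRYPTO}, 2002.

\end{thebibliography}

\end{document}
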